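\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\avg}{avg}

\title{Counting local extrema of eigenfunctions on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a real eigenfunction of the Laplacian on a compact hyperbolic surface, with eigenvalue $1/4+\lambda^2$. We show that, for large $\lambda$, one of the sets $\{|u|>\ell\}$ has at least $\lambda^{3/2+c}$ connected components, where $c>0$ is absolute. In particular, $u$ has at least this many local extrema. The best previous lower bound for the number of critical points was of order $\lambda$. Using an identity of Gu and Yau together with decoupling, we prove that an eigenfunction with few extrema consists of few wave packets. The nonlinear uncertainty principle of Cohen and Dyatlov then gives the count.
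\end{abstract}

\maketitle

\section{Introduction}

A high-frequency eigenfunction on a chaotic surface should have peaks and troughs spaced about a wavelength apart. Yau asked how the number of critical points grows with the eigenvalue \cite[Problem~76]{Yau}. We study this question on hyperbolic surfaces by counting the components of excursion sets, each of which contains a local extremum.

Let $X=\Gamma\backslash\mathbb H$ be a compact hyperbolic surface, with $\Gamma\subset G=\mathrm{PSL}_2(\RR)$. Throughout, $u$ is real-valued and satisfies
\[
 -\Delta u=(\lambda^2+1/4)u,\qquad \int_Xu^2\,dA=1.
\]
We let $N=N(u)$ be the supremum, over $\ell>0$, of the number of connected components of $\{|u|>\ell\}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $X$ and every $u$ as above with $\lambda$ sufficiently large in terms of $X$,
\[
 N(u)\ge\lambda^{3/2+c}.
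\]
In particular, $u$ has at least $\lambda^{3/2+c}$ local extrema.
\end{theorem}

Berry's random-wave model \cite{Berry} predicts the order $\lambda^2$; see \cite{CMW} for the corresponding random count. We reach the exponent $2$ only under a moment hypothesis (Corollary~\ref{cor:moment}). The constant $c$ is not explicit. The level $\ell$ depends on $u$, so the theorem gives no bound for nodal domains.

Jakobson and Nadirashvili found a torus carrying a sequence of eigenfunctions with boundedly many critical points \cite{JN}. Gu and Yau proved that the number of critical points tends to infinity on every closed orientable surface of nonzero Euler characteristic \cite{GY}. Xie, Yau and Zhang strengthened this to $\gg\lambda$ \cite[Thm.~1.1]{XYZ}. Their bound is sharp on the round sphere, and to our knowledge it was also the best one available on compact hyperbolic surfaces. In the presence of a reflection, extrema can be obtained from the nodal domains that meet the fixed curve, as in \cite{GRS,JJ}, but only about $\lambda$ such domains are expected. Theorem~\ref{thm:main} assumes no symmetry, arithmetic structure or equidistribution.

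The analytic core of the paper relates $N(u)$ to the distribution of $u$ in phase space. Put $\delta=\lambda^{-1/2}$, $\nu=1/2+i\lambda$ and $P(x+iy,b)=y/((x-b)^2+y^2)$. For $g\in G$, let $\cD_g$ be the boundary distribution of $u\circ g$ \cite{Hel}, so that $u(gz)=\langle\cD_g,P(z,\cdot)^\nu\rangle$. For $\psi\in C_c^\infty(\RR)$ we define the wave packet transform
\[
 F_\psi(g)=\delta^{-1/2}\langle\cD_g,\psi(\cdot/\delta)\rangle.
\]
This is a function on $\Gamma\backslash G$, and its $L^2$ norm does not depend on $u$.

\begin{theorem}\label{thm:conc}
Fix $\eps>0$ and $\psi\in C_c^\infty(\RR)$, and put $A=\lambda^{-\eps}\min(\lambda^{1/2},\lambda^2/N(u))$. Then
\[
 \int_{\Gamma\backslash G}\min(|F_\psi|^2,A)\,dg\longrightarrow0\qquad(\lambda\to\infty).
\]
\end{theorem}

Thus almost all the mass of $F_\psi$ lies on a set of measure $O(\lambda^\eps(\lambda^{-1/2}+N\lambda^{-2}))$. In Section~\ref{sec:deduction} we show that sets of measure $\lambda^{-1/2+\eta}$ are too small for this, for an absolute $\eta>0$, and Theorem~\ref{thm:main} follows.

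\subsection*{Notation and normalization}
We put $h=\lambda^{-1}$. Implied constants may depend on $X$, on fixed cutoffs and on fixed small exponents. A quantity is \emph{negligible} if it is $O(\lambda^{-M})$ for every $M$. We write $\avg_Q$ for the mean over $Q$, and $MQ$ for the concentric dilate of $Q$.

We use three standard properties of $\cD_g$; see \cite{Rez} and \cite[(1.3)]{RS}. First,
\begin{equation}\label{eq:equiv}
 \langle\cD_{gg_0},\varphi\rangle=\langle\cD_g,|(g_0^{-1})'|^\nu\,\varphi\circ g_0^{-1}\rangle.
\end{equation}
Second, this action on $\varphi$ is unitary and irreducible. Hence, for the Haar probability measure,
\begin{equation}\label{eq:schur}
 \int_{\Gamma\backslash G}|\langle\cD_g,\varphi\rangle|^2\,dg=\frac{\|\varphi\|_{L^2(\RR)}^2}{\pi\operatorname{area}(X)}.
\end{equation}
Third, the Fourier coefficients $d_n(g)$ of $\cD_g$ in the circle model satisfy
\begin{equation}\label{eq:meansquare}
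 \sum_{|n|\le M}|d_n(g)|^2\ll M\qquad(M\ge\lambda).
\end{equation}
This is uniform in $g$, which may be taken in a compact set.

\section{Outline}

We begin with a heuristic count. Suppose that $u$ is a superposition of waves whose directions fill an angle $\beta\gg\delta$. Its crests are a distance about $h$ apart, and interference makes the height of each crest fluctuate over distances $h/\beta$. This suggests $\lambda^2\beta$ extrema per unit area, while the waves occupy a proportion $\beta$ of phase space. Theorem~\ref{thm:conc} is a one-sided form of this relation.

To detect the extrema we use the energy density
\begin{equation}\label{eq:energy}
 E=u^2+\mu^{-2}|\nabla u|^2,\qquad \mu^2=\lambda^2+1/4,
\end{equation}
whose Euclidean analogue is constant for a plane wave. In Section~\ref{sec:energy} we show that, where $u^2$ has size $s$, the function $E$ is nearly constant on most discs of radius much less than $\min(\delta,\lambda/(sN))$. In Section~\ref{sec:crossing} we show that two families of wave packets crossing at angle $\beta$ make the energy of the nearby directions oscillate at scale $h/\beta$. These facts should be incompatible when $\beta$ is much larger than $\max(\delta,sN/\lambda^2)$.

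There are two obstacles. The families might meet only at small focal spots, which would produce few extrema. We exclude this by the sixth moment bound of Section~\ref{sec:packets}. Also, packets travelling at wider angles might conceal the oscillation. In Section~\ref{sec:spread} we therefore work at the widest angle at which crossings carry appreciable mass. Wider crossings then occupy a small set, which we avoid by means of C\'ordoba's maximal inequality. Section~\ref{sec:completion} converts the absence of crossings into Theorem~\ref{thm:conc}.

\subsection*{Comparison with earlier methods}
Lemma~\ref{lem:flux} is a version of the weighted critical point inequality of Gu and Yau \cite[Props.~2.2--2.3]{GY}. Lemma~\ref{lem:CR} is a version of the approximate Cauchy--Riemann equation of Xie, Yau and Zhang \cite[Lem.~4.1]{XYZ}, and we follow their computation. We include both proofs because we count excursion components and allow nonisolated critical points. In \cite{XYZ} the hypothesis of $o(\lambda)$ critical points produces a holomorphic limit on the whole surface. We use the equation only on discs of radius at most $\delta$, where it remains informative for much larger $N$.

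Lemma~\ref{lem:sixth} is a form of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}; see \cite{ILX} for variable coefficients. Section~\ref{sec:crossing} rests on the observation of Fefferman and Zygmund that two points of a short convex arc are determined by their difference \cite{Fef,Zyg}. The selection of an angle is in the spirit of Bourgain and Guth \cite{BG}.

The measure $\lambda^{-1/2}$ corresponds to the entropy bound $1/2$ of Anantharaman and Nonnenmacher \cite{AN}. A single plane wave already occupies this much of phase space, so we have to go beyond it. We use the uncertainty principle of Cohen and Dyatlov \cite{CD}, which is part of their announced work on the entropy of semiclassical measures. Uncertainty principles with the phase $\log|x-y|$ go back to Dyatlov and Zahl \cite{DZ}.

\section{From concentration in phase space to local extrema}\label{sec:deduction}

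Here we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:conc}. For $\cY\subset\RR$, let $\cY(r)$ be its $r$-neighborhood, and let $M_r(\cY)$ be the supremum of $|\cY\cap I|$ over intervals of length $r$. The following is \cite[Thm.~1.1]{CD}, with its parameters $(\zeta,\beta,\epsilon)$ equal to $(1/10,\gamma,\gamma/100)$.

\begin{theorem}[Cohen--Dyatlov]\label{thm:CD}
There is an absolute $\gamma\in(0,1/20]$ with the following property. Let $\mathcal B$ have kernel $h^{-1/2}e^{i\Theta(x,y)/h}a(x,y)$. Suppose that $\Theta$ is a fixed smooth real phase, and that $a$ is bounded in $C^\infty$ and supported in a fixed compact set on which $\Theta_{xy}$ and $\partial_x\partial_y\log|\Theta_{xy}|$ do not vanish. Let $\cX,\cY\subset\RR$ and $m_{\cY}\ge|\cY|$ satisfy
\begin{gather*}
 |\cX|m_{\cY}\ll h^{1-\gamma/100},\qquad
 M_{|\cY(h^{1/2})|}(\cY)\ll h^{1/10}m_{\cY},\qquad
 M_{h^\gamma}(\cY)\ll h^{33\gamma/100}m_{\cY},\\
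 M_r(\cY)\ll r^{9/10}h^{1/10-\gamma}\qquad(h\le r\le h^{1/2}).
\end{gather*}
Then $\|\one_{\cX}\mathcal B\one_{\cY}\|_{L^2\to L^2}\ll h^{\gamma/100}$.
\end{theorem}

The phase $-2\log|x-y|$ satisfies these conditions off the diagonal. We fix $\eta\le\gamma/200$ such that $1/\eta$ is an even positive integer.

Choose even $m_0,m\in C_c^\infty(\RR\setminus\{0\})$ with values in $[0,1]$, with $m_0=1$ on $[1,2]$ and $m=1$ near $\supp m_0$. Put $v_g=h^{1/2}m_0(-ih\partial)\cD_g$. If $n_b$ is translation by $b$, then $v_g(b)=v_{gn_b}(0)$. By \eqref{eq:schur} and \eqref{eq:meansquare}, for every fixed bounded interval $J$,
\begin{equation}\label{eq:vmass}
 \sup_g\int_J|v_g|^2\ll1,\qquad \int_{\Gamma\backslash G}\int_0^1|v_g|^2\,db\,dg\gg1.
\end{equation}
The Fourier transform of $x\mapsto P(x+iy,0)^\nu$ is $c_\lambda|\xi|^{i\lambda}\sqrt yK_{i\lambda}(|\xi|y)$, with $c_\lambda\ne0$. Since $u$ and $K_{i\lambda}$ are real and $y$ is arbitrary, $c_\lambda|\partial|^{i\lambda}v_g$ is real. Thus the contraction $\cT=(c_\lambda/\overline{c_\lambda})\,m(-ih\partial)|\partial|^{2i\lambda}$ satisfies
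\begin{equation}\label{eq:real}
 \cT v_g=\overline{v_g},\qquad \cT^*\cT v_g=v_g.
\end{equation}
By stationary phase, $\cT$ is convolution with $h^{-1/2}|t|^{-2i\lambda}a(t)$, up to a negligible Schwartz kernel. Here $a$ is bounded in $C^\infty$ and supported in a fixed compact subset of $\RR\setminus\{0\}$. We fix an interval $J$ centered at zero such that $J/10$ contains $\supp a$ and $[-2,2]$.

Take $\psi_0\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$. Let $F_k$ be the transform with window $\psi_0(x)e^{ikx}$, and put $F_*^2=\sum_{k\in\mathbb Z}(1+k^2)^{-1}|F_k|^2$. Then $\int F_*^2\ll1$. Expanding in a Fourier series shows that $|F_\psi|\ll F_*\sup|\psi'|$ whenever $\supp\psi\subset[-1,1]$.

\begin{lemma}\label{lem:transfer}
The following hold up to negligible errors.

\textup{(a)} Let $h^{1-2\eta}\le r\le r_0$, with $r_0$ a small constant. Let $\chi$ be supported in an interval of length $2r$, with $\chi^{(j)}\ll_jr^{-j}$. For each $b$ there is $g_0\in G$, independent of $g$, such that $|\cT(\chi v_g)(b)|\ll r^{1/2}F_*(gg_0)$.

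\textup{(b)} There is $g_1\in G$ such that, for each fixed $k$, we have $|F_k(gn_bg_1)|=|\cT_kv_g(b)|$. Here $\cT_k$ is convolution with $h^{-1/2}t^{-2i\lambda}a_k(t)$ for a fixed $a_k\in C_c^\infty((1,2))$.
\end{lemma}

\begin{proof}
For $b_0\ne b$ and $t_0>0$, define $g_0$ by $g_0^{-1}(x)=t_0((b-x)^{-1}-(b-b_0)^{-1})$. Then \eqref{eq:equiv} gives
\begin{equation}\label{eq:mobius}
 |F_\psi(gg_0)|=(t_0/\delta)^{1/2}\,\bigl|\langle\cD_g,|b-x|^{-1-2i\lambda}\psi(g_0^{-1}(x)/\delta)\rangle\bigr|.
\end{equation}
In (a), let $b_0$ be the center of the interval; we may assume $|b-b_0|\asymp1$. The value $\cT(\chi v_g)(b)$ is the pairing of $\cD_g$ with $m_0(-ih\partial)[\chi(x)a(b-x)|b-x|^{-2i\lambda}]$. Expanding in powers of $h/r$, this function is $\widetilde\chi(x)|b-x|^{-2i\lambda}$ up to a negligible error, where $\widetilde\chi$ has the same properties as $\chi$. Now use \eqref{eq:mobius} with $t_0$ a small multiple of $\delta/r$.

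In (b), take $b_0=b-3/2$ and $t_0=100\delta$, so that $g_0=n_bg_1$. The test function in \eqref{eq:mobius} has local frequency $2\lambda/(b-x)\in(\lambda,2\lambda)$. We may therefore replace $\cD_g$ by $h^{-1/2}v_g$.
\end{proof}

\begin{proposition}\label{prop:spread}
Put $A=\lambda^{1/2-\eta}$. There is no sequence of eigenfunctions with $\lambda\to\infty$ along which $\int\min(|F_\psi|^2,A)\,dg\to0$ for every fixed $\psi$.
\end{proposition}

\begin{proof}
Suppose there is. We will show that a suitable $v_g$ lives on a set which has dimension $1/2$ at every scale.

The functions $F_k$ have equal norms, so $\int\min(F_*^2,A)\to0$. Lemma~\ref{lem:transfer}(a) with $r=r_0$, a partition of unity and \eqref{eq:real} give
\begin{equation}\label{eq:vlow}
 \int_{\Gamma\backslash G}\int_J\min(|v_g|^2,A)\,db\,dg\to0.
\end{equation}
The set $\cX_g=\{b\in J:|v_g(b)|^2>A\}$ has measure $O(1/A)$. By Cauchy--Schwarz, $|\cT_k(\one_{\cX_g}v_g)|^2\ll_kh^{-1/2-\eta}$. The rest of $\cT_kv_g$ has mean square $o(1)$ on $\Gamma\backslash G\times[0,1]$, by \eqref{eq:vlow} and the $L^2$ boundedness of $\cT_k$. By Lemma~\ref{lem:transfer}(b), the integral of $|F_k|^2$ over any set of measure $O(h^{1/2+2\eta})$ is $o(1)$. Summing over $k$, we find that $F_*^2$ has integral $o(1)$ over $\{F_*^2>h^{-1/2-2\eta}\}$.

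Consider the finitely many scales $r=h^{j\eta}$ with $1\le j\le1/\eta-2$. At each scale let $I$ run through the grid intervals of length $r$ with $2I\subset J$. Let $0\le\psi_I\le1$ be a smooth cutoff at scale $r$, equal to one on $I$ and supported in $2I$. By Lemma~\ref{lem:transfer}(a), the invariance of Haar measure and \eqref{eq:vmass}, we can choose $g$ such that $v=v_g$ satisfies $\int_0^1|v|^2\gg1$ and, at each scale,
\begin{equation}\label{eq:tails}
 \int_J\min(|v|^2,A)+\sum_I\int\min(|w_I|^2,Ar)+\sum_I\int_{|w_I|^2>rh^{-1/2-3\eta}}|w_I|^2=o(1).
\end{equation}
Here $w_I=\cT(\psi_Iv)$. Put $p_I=\|\psi_Iv\|_2^2$, which differs negligibly from $\|w_I\|_2^2$.

\emph{Intervals of small mass.} The sets $\{|\psi_Iv|^2>A\}$ and $\{|w_I|^2>Ar\}$ have measures at most $p_I/A$ and $p_I/(Ar)$. The Hilbert--Schmidt norm of $\cT$ between them is $O(p_Ir^{-1/2}h^{-\eta})$. If $p_I\le r^{1/2}h^{2\eta}$, this norm is $o(1)$, and hence
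\[
 p_I\ll\int_{2I}\min(|v|^2,A)+\int\min(|w_I|^2,Ar)+h^{10}.
\]
These intervals have total mass $o(1)$. Thus $v$ is $o(1)$ in $L^2((J/2)\setminus\cY_r)$, where $\cY_r$ is a union of $O(r^{-1/2}h^{-2\eta})$ intervals of length $r$.

\emph{Intervals of large mass.} The number $r'=h^{1-\eta}/r$ is also one of our scales. Let $0\le\zeta\le1$ be smooth at scale $r'$ and equal to one on $\cY_{r'}$, with
\[
 |\supp\zeta|\ll(r')^{1/2}h^{-2\eta}=r^{-1/2}h^{1/2-5\eta/2}.
\]
Put $\mathcal Z=\cT^*(1-\zeta)\cT$. By \eqref{eq:real}, $\mathcal Zv=o(1)$ in $L^2([-1,2])$. Integration by parts shows that the kernel of $\mathcal Z$ is negligible for $|x-y|\ge rh^{\eta/2}$. Cutting $\RR$ into intervals of this length gives
\[
 \|[\mathcal Z,\psi_I]v\|_2\ll h^{\eta/2}\|v\|_{L^2(3I)}+h^{10}.
\]
Summing over the $I$ that meet $[0,1]$, we obtain
\[
 \sum_I\int(1-\zeta)|w_I|^2=\sum_I\int(\mathcal Z\psi_Iv)\,\overline{\psi_Iv}=o(1).
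\]
Together with \eqref{eq:tails}, this shows that
\[
 p_I\le|\supp\zeta|\,rh^{-1/2-3\eta}+e_I\ll r^{1/2}h^{-11\eta/2}+e_I,\qquad \sum_Ie_I=o(1),
\]
with $e_I\ge0$. So those of these intervals with $p_I>r^{1/2}h^{-6\eta}$ have total mass $o(1)$.

Let $\cY$ be $\cX_g\cap[0,1]\cap\cY_{h^{1/2}}$ with the intervals of large mass removed, at all our scales. Then $\int_{\cY}|v|^2\gg1$. Each remaining interval has $|\cY\cap I|\le p_I/A$. Passing to neighboring scales, we get
\[
 |\cY|\le|\cX_g|\ll h^{1/2-\eta},\qquad |\cY(h^{1/2})|\ll h^{1/4-2\eta},\qquad
 M_r(\cY)\ll h^{1/2-8\eta}r^{1/2}\quad(h\le r\le1).
\]
Since $\eta\le\gamma/200$, Theorem~\ref{thm:CD} applies with $\cX=\cX_g$ and $m_{\cY}\asymp h^{1/2-\eta}$. By \eqref{eq:real} and \eqref{eq:tails},
\[
 \int_{\cY}|v|^2=\int\cT(\one_{\cY}v)\,v=\int_{\cX_g}\cT(\one_{\cY}v)\,v+o(1)=o(1).
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
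Take $c=\eta/2$. If $N(u)<\lambda^{3/2+c}$ along a sequence, then Theorem~\ref{thm:conc} with $\eps=\eta/2$ contradicts Proposition~\ref{prop:spread}.
\end{proof}

A moment bound for $F_\psi$ would give the predicted exponent.

\begin{corollary}\label{cor:moment}
Fix $\psi\ne0$ and $p>2$. If a sequence of eigenfunctions with $\lambda\to\infty$ satisfies $\|F_\psi\|_p\le\lambda^{o(1)}$, then $N(u)\ge\lambda^{2-o(1)}$.
\end{corollary}

\begin{proof}
Otherwise $N\le\lambda^{2-2\eps}$ along a subsequence, for some $0<\eps<1/4$. Then $A\ge\lambda^\eps$ in Theorem~\ref{thm:conc}, and
\[
 \int|F_\psi|^2\le\int\min(|F_\psi|^2,A)+A^{1-p/2}\int|F_\psi|^p\to0,
\]
contrary to \eqref{eq:schur}.
\end{proof}

\section{Wave packet bounds}\label{sec:packets}

We now lift $u$ to the Klein disc, in which geodesics are chords. Fix discs $\Omega_0\Subset\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset\{|x|<1\}$ centered at zero, with $\Omega_0$ containing a fundamental domain. Points $\omega$ of the unit circle are identified with their angles. Put
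\[
 \phi(x,\omega)=\log\frac{\sqrt{1-|x|^2}}{1-x\cdot\omega},\qquad
 u[a](x)=\int e^{\nu\phi(x,\omega)}a(\omega)f(\omega)\,d\omega.
\]
Here $f$ is the Fourier series of the boundary distribution of $u$, truncated at a large multiple of $\lambda$. By \eqref{eq:meansquare} and integration by parts, $\|f\|_2^2\ll\lambda$, and $u-u[1]$ is negligible on $\Omega_3$ with all derivatives.

The covector $\xi(\omega)=\xi(x,\omega)=d_x\phi(x,\omega)$ runs once through the ellipse $|\xi|_x=1$, where $|\cdot|_x$ is the hyperbolic norm. Write $\phi_y(\omega)=\phi(x+y,\omega)-\phi(x,\omega)$. Direct computation gives
\begin{equation}\label{eq:phase}
 \phi_y(\omega)-\phi_y(\omega_0)=-\log\left(1-\frac{y\cdot(\xi(\omega)-\xi(\omega_0))}{1-y\cdot\omega_0/(1-x\cdot\omega_0)}\right),
 \qquad (\omega_0-x)\cdot\xi'(\omega_0)=0.
\end{equation}
Let $R_\alpha(x,\omega_0)$ be the rectangle centered at $x$, of width $\delta$ and of length $\delta/\alpha$ in the direction $\omega_0-x$. If $x+y$ lies in this rectangle and $|\omega-\omega_0|\ll\alpha$, then $y\cdot(\xi(\omega)-\xi(\omega_0))\ll\delta\alpha$.

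Take a smooth partition of unity $(\chi_\theta)$ at scale $\delta$, with $\chi_\theta$ supported in the \emph{cap} $\theta=\{|\omega-\omega_\theta|\le2\delta\}$. Define
\[
 u_{\theta,k}=u[\chi_\theta e^{ik(\omega-\omega_\theta)/\delta}],\qquad
 S_\theta=h+\sum_{k\in\mathbb Z}\frac{|u_{\theta,k}|^2}{1+k^2},\qquad S=\sum_\theta S_\theta.
\]
Since $\xi'\ne0$, the standard $L^2$ bound for oscillatory integrals \cite[Ch.~2]{Sogge} gives, uniformly in $k$,
\begin{equation}\label{eq:L2}
 \int_{\Omega_3}\sum_\theta|u_{\theta,k}|^2\ll h\|f\|_2^2\ll1,\qquad \int_{\Omega_3}S\ll1.
\end{equation}

The sum over $k$ in $S_\theta$ is a squared $H^{-1}$ norm in the variable $(\omega-\omega_\theta)/\delta$. Lipschitz functions belong to $H^1$ and act boundedly on $H^{-1}$ by multiplication. Therefore
\begin{equation}\label{eq:dominate}
 |u[\chi_\theta a]|^2\ll S_\theta\sup_\theta(|a|+\delta|a'|)^2,\qquad
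 S_\theta(x+y)\ll S_\theta(x)\sup_\theta(1+|\phi_y'|/\delta)^2.
\end{equation}
By \eqref{eq:phase}, if $|\omega_\theta-\omega_0|\ll\alpha$ and $M\ge1$, then within $\Omega_3$
\begin{equation}\label{eq:constant}
 M^{-2}S_\theta(x)\ll S_\theta\ll M^2S_\theta(x)\quad\text{on }MR_\alpha(x,\omega_0).
\end{equation}
Likewise, $S_\theta$ varies by a bounded factor along each chord ending at $\omega_\theta$. A chord meets the $w$-neighborhood of $\partial\Omega_0$ in length $O(w^{1/2})$, so
\begin{equation}\label{eq:annulus}
 \int_{\operatorname{dist}(x,\partial\Omega_0)\le w}S\ll w^{1/2}
\end{equation}
for small $w$.

From now on an \emph{arc} $I$ is a set of consecutive caps, possibly all of them, and $|I|$ is its angular length. We put $\chi_I=\sum_{\theta\in I}\chi_\theta$, $S_I=\sum_{\theta\in I}S_\theta$ and
\[
 u_I^*(x)=\sup_a|u[\chi_Ia](x)|,\qquad \Lambda=\sup_I\,(u_I^*)^6S_I^{-2}.
\]
The first supremum is over $a$ with $|I|^j|a^{(j)}|\le1$ on $\supp\chi_I$ for $0\le j\le3$.

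\begin{lemma}\label{lem:sixth}
Uniformly in $I$,
\[
 \int_{\Omega_2}\frac{(u_I^*)^6}{S_I^2}\le\lambda^{o(1)}\int_{\Omega_3}S_I,\qquad
 \int_{\Omega_2}\Lambda\le\lambda^{o(1)}.
\]
\end{lemma}

\begin{proof}
Every arc is a union of $O(\log\lambda)$ dyadic arcs, so the second bound follows from the first and \eqref{eq:L2}. For the first, expand $a$ in exponentials $e_n$ with a common period comparable to $|I|$. The coefficients are $O((1+|n|)^{-3})$. It thus suffices to prove the bound for $v_I=u[\chi_Ie_n]$, with an extra factor $(1+|n|)^6$.

Fix $\kappa>0$. If $\alpha=|I|\ge\lambda^\kappa\delta$, divide $I$ into arcs $I'$ of length about $(\alpha\delta)^{1/2}$. Cover the domain by rectangles $R=R_\alpha(x,\omega_0)$ whose doubles have bounded overlap, where $\omega_0$ is the center of $I$. On $2R$, the logarithmic term in \eqref{eq:phase} differs from $y\cdot(\xi(\omega)-\xi(\omega_0))$ by $O(\delta^2)=O(h)$. The same holds for derivatives at the scale of $R$.

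Multiply each $v_{I'}$ by $e^{-i\lambda\phi(\cdot,\omega_0)}$ and by a smooth cutoff for $R$, and rescale $R$ to a square of side $\alpha/\delta$. For any fixed $\kappa'>0$, the resulting Fourier transforms are negligible outside the $\lambda^{\kappa'}\delta/\alpha$-neighborhoods of consecutive pieces, of length about $(\delta/\alpha)^{1/2}$, of a uniformly convex curve. The decoupling theorem of Bourgain and Demeter \cite{BD} gives
\[
 \|v_I\|_{L^6(R)}^2\le\lambda^{o(1)}\sum_{I'}\|v_{I'}\|_{L^6(2R)}^2+h^{100}.
\]
By \eqref{eq:constant} and H\"older's inequality with weights $S_{I'}(x)$,
\[
 \int_R\frac{|v_I|^6}{S_I^2}\le\lambda^{o(1)}\sum_{I'}\int_{2R}\frac{|v_{I'}|^6}{S_{I'}^2}+h^{50}.
\]
Sum over $R$ and iterate. After $O_\kappa(1)$ steps the domain has grown by $o(1)$, and each arc $I''$ has $O(\lambda^\kappa)$ caps. Then \eqref{eq:dominate} gives $|v_{I''}|^6S_{I''}^{-2}\ll\lambda^{3\kappa}(1+|n|)^6S_{I''}$. The additive errors are absorbed since $S_I\ge h$, and $\kappa$ is arbitrary.
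\end{proof}

\section{The energy density}\label{sec:energy}

In this section gradients and norms are hyperbolic, and $\perp$ denotes positive rotation by a right angle. The critical set of $u$ has measure zero. Off this set, put
\[
 n=\frac{\nabla u}{|\nabla u|},\qquad q=\frac{|\nabla E|^2}{|\nabla u|^2},\qquad
 H=\mu^{-2}\nabla^2u+u\,n\otimes n,\qquad \vartheta(Y)=\langle\nabla_Yn,n^\perp\rangle,
\]
with $E$ as in \eqref{eq:energy}. The symmetric tensor $H$ is trace-free, so $H(n^\perp)=-(Hn)^\perp$. Differentiating $E$ gives $\nabla E=2|\nabla u|Hn$. It follows that
\begin{equation}\label{eq:theta}
 |H|\ll q^{1/2},\qquad \vartheta(Y)=-\frac{\mu^2\langle Y,(\nabla E)^\perp\rangle}{2|\nabla u|^2}.
\end{equation}

\begin{lemma}\label{lem:flux}
For every $K>0$, we have $\int_{\{E\le K\}}q\,dA\ll h^2KN$.
\end{lemma}

\begin{proof}
Let $t>0$ be a regular value of both $E$ and $u^2$. Then $V=\{u^2\ge t\}$ lies in $U=\{E>t\}$, and $u$ has no critical point in the closure of $U\setminus V$. Since $d\vartheta=\pm dA$, Stokes' theorem gives $\int_{\partial U}\vartheta=\int_{\partial V}\vartheta+O(1)$. The field $n$ is normal to $\partial V$. By Gauss--Bonnet, the last integral is therefore $2\pi\chi(V)+O(1)$. Every component of $V$ has nonempty boundary, so $\chi(V)\le N$. Now \eqref{eq:theta} yields
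\[
 \int_{\{E=t\}}\frac{\mu^2|\nabla E|}{2|\nabla u|^2}=\int_{\partial U}\vartheta\ll N.
\]
Integrate over $0<t<K$ and use the coarea formula.
\end{proof}

We next introduce the tensors
\[
 T=\mu^{-2}(\nabla u\otimes\nabla u-u\nabla^2u)=E\,n\otimes n-uH,\qquad \Phi=ET-\tfrac12E^2\,\mathrm{Id}.
\]
The Ricci identity gives $\dv T=\mu^{-2}u\nabla u=O(hE)$. The tensor $\Phi$ is trace-free, and
\begin{equation}\label{eq:modulus}
 \sqrt2\,|\Phi|=E^2+O(E^{3/2}q^{1/2}).
\end{equation}

\begin{lemma}\label{lem:CR}
For every smooth vector field $Y$ and every $K>0$,
\begin{align*}
 \int_X\langle\Phi,\nabla Y\rangle\ll{}&\int_{E>K}(E^2+|T|^2)|\nabla Y|+hK\int_XE|Y|\\
 &+\int_{E\le2K}\bigl(E^{3/2}q^{1/2}|\nabla Y|+\lambda Kq|Y|\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Choose a smooth $p$ with $0\le p'\le1$, with $p(t)=t$ for $t\le K$ and $p'(t)=0$ for $t\ge2K$. Put $p_1(t)=\int_0^tt'p'(t')\,dt'$. The tensor $\Phi_K=p(E)T-p_1(E)\mathrm{Id}$ equals $\Phi$ where $E\le K$. Replacing $\Phi$ by $\Phi_K$ thus costs the first term on the right. We have
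\[
 \dv\Phi_K=p(E)\dv T-p'(E)uH\nabla E-Ep'(E)\langle\nabla E,n^\perp\rangle n^\perp.
\]
The first summand is $O(hKE)$, and the second is $O(\lambda Kq\one_{E\le2K})$.

For the third, put $W=Ep'(E)\arcsin(u/\sqrt E)$. Since $(\nabla E)^\perp$ annihilates functions of $E$,
\[
 -Ep'(E)\langle\nabla E,n^\perp\rangle=\mu^{-1}\langle(\nabla E)^\perp,\nabla W\rangle.
\]
We multiply by $\langle n^\perp,Y\rangle$ and integrate by parts. This is allowed because $W$ and $\langle n^\perp,Y\rangle(\nabla E)^\perp$ extend to Lipschitz objects on $X$. Indeed, the arcsine is the argument of the Lipschitz function $\mu^{-1}|\nabla u|+iu$, which has modulus $\sqrt E$. Also, for fixed $u$ we have $\nabla E=O(|\nabla u|)$ and $\nabla n=O(|\nabla u|^{-1})$. As $(\nabla E)^\perp$ is divergence-free, the result is
\[
 \ll h\int_{E\le2K}E|\nabla E|\bigl(|\nabla Y|+|\vartheta||Y|\bigr).
\]
Finally, $h|\nabla E|\ll(Eq)^{1/2}$ and $|\nabla E||\vartheta|=\mu^2q/2$.
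\end{proof}

For a function $V$ on the disc, write $\osc_rV(x)=\avg_{|x'-x|\le r}|V(x')-V(x)|$.

\begin{proposition}\label{prop:smooth}
For $s\ge1$ and $h\le r\le\delta$, put $\rho=hrsN+r/\delta$. Then
\[
 \int_{\Omega_1\cap\{S\le s\}}(\osc_rE)^2\le\lambda^{o(1)}s\rho^{1/6}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be the domain of integration and $\Sigma'$ its $C\delta$-neighborhood, with $C$ a large constant. By \eqref{eq:constant}, $S\ll s$ on $\Sigma'$. The definition of $\Lambda$, applied to the whole circle, gives $E+|T|\ll(\Lambda S^2)^{1/3}+h$. By Lemma~\ref{lem:sixth} and H\"older's inequality,
\begin{equation}\label{eq:moments}
 \int_{\Sigma'}(E+|T|)^j\le\lambda^{o(1)}s^{j-1}\qquad(j=1,2,3).
\end{equation}
We may therefore assume $\rho\le1$. Put $K=s\rho^{-1/6}$ and $w=r\rho^{-1/2}\le\delta$. By \eqref{eq:moments} and Lemma~\ref{lem:flux}, each of
\begin{equation}\label{eq:errors}
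 \int_{\Sigma'\cap\{E>K\}}(E^2+|T|^2),\qquad
 \int_{\Sigma'\cap\{E\le2K\}}\bigl(E^{3/2}q^{1/2}+w\lambda Kq\bigr),\qquad
 whK\int_{\Sigma'}E
\end{equation}
is at most $\lambda^{o(1)}s\rho^{1/6}$.

Pass to the conformal disc coordinate $z$, which is bi-Lipschitz equivalent to $x$ on $\Omega_3$. Put $\Psi=\Phi_{11}-i\Phi_{12}$, using covariant components. Since $\Phi$ is symmetric and trace-free,
\[
 \int\langle\Phi,\nabla Y\rangle\,dA=2\operatorname{Re}\int\Psi\,\bar\partial(Y^1+iY^2)\,d^2z.
\]
Let $\varrho_w$ be a radial mollifier supported in $|z|\le w$, and put $k=(\varrho_{h^{10}}-\varrho_w)*(\pi z)^{-1}$. By the mean value property, $k$ is supported in $|z|\le w$. Moreover,
\[
 \bar\partial k=\varrho_{h^{10}}-\varrho_w,\qquad \|k\|_1\ll w,\qquad \|\nabla k\|_1\ll\log\lambda.
\]
Apply Lemma~\ref{lem:CR} to $k(z_0-\cdot)$ and $ik(z_0-\cdot)$, and integrate over $z_0$ in an $O(r)$-neighborhood of $\Sigma$. We have $\Psi*\varrho_{h^{10}}=\Psi+O(h)$. Thus \eqref{eq:errors} shows that $\Psi-\Psi*\varrho_w$ has $L^1$ norm at most $\lambda^{o(1)}s\rho^{1/6}$ on this neighborhood. By \eqref{eq:moments}, a translation of size $O(r)$ changes $\Psi*\varrho_w$ by at most $\lambda^{o(1)}sr/w$ in $L^1(\Sigma)$.

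The ratio $|\Psi|/|\Phi|$ is a fixed smooth positive function. We use \eqref{eq:modulus} where $E\le K$, and the first bound in \eqref{eq:errors} elsewhere, to obtain $\int_\Sigma\osc_r(E^2)\le\lambda^{o(1)}s\rho^{1/6}$. Since $E\ge0$, we have $(\osc_rE)^2\le\osc_r(E^2)$.
\end{proof}

\section{Crossing wave packets}\label{sec:crossing}

Fix $0<\eps<1/10$, and put $L=\lambda^\kappa$ with $\kappa>0$ sufficiently small in terms of $\eps$. In this section and the next, $U\lesssim V$ means $U\ll L^CV$, where $C$ is independent of $\kappa$.

Let $\lambda^\eps\delta\le\beta\le\pi$. Divide the caps into arcs $\sigma$ of nearly equal length, about $\beta/L^2$, with centers $\omega_\sigma$. Let $\sigma^+$ be the union of $\sigma$ and its two neighbors. Choose a smooth cutoff $a_\sigma$ at scale $|\sigma|$, equal to one on $\supp\chi_\sigma$ and supported where $\chi_{\sigma^+}=1$. Put $u_\sigma=u[a_\sigma]$, so that $|u_\sigma|\ll u_{\sigma^+}^*$. We say that $\sigma$ and $\sigma'$ \emph{cross at $x$} if
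\[
 |\omega-\omega'|\asymp\beta,\qquad |\xi(x,\omega)+\xi(x,\omega')|_x\gg L^{-1}
 \qquad(\omega\in\sigma^+,\ \omega'\in\sigma'^+).
\]
The second condition excludes nearly opposite directions. These occur in every real wave and cause no oscillation of $E$.

\begin{lemma}\label{lem:overlap}
Put $Q_\sigma(x)=L^{C_1}R_\beta(x,\omega_\sigma)$, where $C_1$ is a sufficiently large absolute constant. If $\sigma,\sigma'$ cross at $x\in\Omega_1$ and $|k|,|k'|\le L^5$, then
\[
 \sum_{\theta\in\sigma}|u_{\theta,k}(x)|^2\sum_{\theta'\in\sigma'}|u_{\theta',k'}(x)|^2\lesssim\avg_{Q_\sigma(x)}|u_\sigma u_{\sigma'}|^2+h^{10}.
\]
\end{lemma}

\begin{proof}
Let $\beta Y_1$ and $Y_2$ be the components of $y$ across and along $\omega_\sigma-x$. Write $(\omega,\omega')=(\omega_\sigma+\beta t_1,\omega_\sigma+\beta t_2)$ and $\lambda_1=\lambda\beta^2\ge\lambda^{2\eps}$. Then
\[
 (u_\sigma\overline{u_{\sigma'}})(x+y)=\mathcal Uf_1(Y):=\int e^{i\lambda_1\Theta(Y,t)}a(Y,t)f_1(t)\,dt,
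\]
where
\[
 f_1=\beta^2(a_\sigma e^{\nu\phi(x,\cdot)}f)(\omega)\,\overline{(a_{\sigma'}e^{\nu\phi(x,\cdot)}f)(\omega')},\qquad
 \Theta=\beta^{-2}(\phi_y(\omega)-\phi_y(\omega')).
\]
By \eqref{eq:phase}, $\Theta$ and $a\asymp1$ have bounded derivatives of every order. Also $\Theta(0,t)=0$, and
\[
 |\det\partial_Y\partial_t\Theta(0,t)|\asymp\beta^{-1}|\det(\xi'(\omega),\xi'(\omega'))|\gg L^{-1}.
\]
Localize $\mathcal U$ smoothly to boxes of side $O(L^{-2})$ around $Y=0$ and $\supp f_1$. Then $\lambda_1\mathcal U$ is an elliptic Fourier integral operator with large parameter $\lambda_1$. It has a microlocal left inverse $\lambda_1\mathcal P\mathcal U^*$, where $\mathcal P$ is a pseudodifferential parametrix for $\lambda_1^2\mathcal U^*\mathcal U$; see \cite{Zworski}. Each order of the construction gains $\lambda_1^{-1}$ and loses a fixed power of $L$. Hence this inverse has $L^2$ norm $\lesssim1$.

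By duality, the square root of the left side of the lemma equals $|\int f_1f_2\,dt|$. Here $f_2$ is the product of $\sum_{\theta\in\sigma}c_\theta\chi_\theta e^{ik(\omega-\omega_\theta)/\delta}$ and the conjugate of a similar sum for $\sigma'$, both with coefficient vectors of norm one. Thus $\|f_2\|_2\ll\lambda_1^{-1/2}$, and each derivative of $f_2$ costs $\lesssim\lambda_1^{1/2}$.

Applying the transpose of the inverse to $f_2$, we obtain $f_3$ with $\|f_3\|_2\lesssim\lambda_1^{1/2}$ and $\int f_1f_2=\int f_3\,\mathcal Uf_1$, up to a negligible error. Since $|\partial_t\Theta|\gg|Y|/L$, integration by parts in $t$ shows that $f_3$ is negligible unless $|Y|\lesssim\lambda_1^{-1/2}$. This region corresponds to $Q_\sigma(x)$, and Cauchy--Schwarz completes the proof.
\end{proof}

We next recover $u_\sigma\overline{u_{\sigma'}}$ from the oscillation of an energy. There are two cases.
\begin{itemize}
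\item[(i)] The arc $\tau$ contains $\sigma^+\cup\sigma'^+$, with $|\tau|\le\lambda^{\eps/4}\beta$ and $|\tau|=o(1)$. We put $E_\tau=4|u[\chi_\tau]|^2$.
\item[(ii)] We have $\beta\ge L^{-1}$ and $\tau$ is the whole circle. We put $E_\tau=E$.
\end{itemize}

\begin{lemma}\label{lem:extract}
Put $r=C/(\lambda\beta)$ and $Q'(x)=L^{C_2}(\delta/\beta)R_\beta(x,\omega_\sigma)$, with $C$ and $C_2$ sufficiently large and independent of $\kappa$. If $\sigma,\sigma'$ cross at $x\in\Omega_1$, then in either case
\[
 |u_\sigma u_{\sigma'}|(x)\lesssim\avg_{Q'(x)}\bigl(\osc_rE_\tau+\lambda^{-\eps}(u_\tau^*)^2\bigr)+h^{10}.
\]
\end{lemma}

\begin{proof}
We freeze the phase at $x$ by setting
\[
 U[a](y)=\int e^{i\lambda y\cdot\xi(\omega)}e^{\nu\phi(x,\omega)}a(\omega)f(\omega)\,d\omega.
\]
Then $U[a](0)=u[a](x)$.

In case (i), put $\Pi=4|U[\chi_\tau]|^2$. For $x+y\in Q'(x)$ and $\omega\in\tau$, we have $|y|\lesssim\lambda^{-2\eps}$ and $\lambda|y\cdot(\xi(\omega)-\xi(\omega_\sigma))|\lesssim\lambda^{\eps/2}$. By \eqref{eq:phase}, freezing changes the integrand by a unimodular factor independent of $\omega$, times a factor $1+O(\lambda^{-\eps})$. The error bound also holds for derivatives at scale $|\tau|$. Hence
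\begin{equation}\label{eq:freeze}
 \Pi(y)=E_\tau(x+y)+O\bigl(\lambda^{-\eps}u_\tau^*(x+y)^2+h^{20}\bigr).
\end{equation}
The map $(\omega,\omega')\mapsto\lambda(\xi(\omega)-\xi(\omega'))$ is injective on $\tau\times\tau$ off the diagonal. Let $\mathfrak m$ be the Fourier multiplier whose value at this frequency is $a_\sigma(\omega)a_{\sigma'}(\omega')/4$. Then
\[
 U[a_\sigma]\overline{U[a_{\sigma'}]}=\mathfrak m(D)\Pi.
\]

In case (ii), $Q'(x)$ has diameter $\lesssim h$. There $u$ and $h\nabla u$ differ from $U[1]$ and $h\nabla U[1]$ by $O(h^{1/2}u_\tau^*)$, up to negligible terms. Since $u$ is real, the same holds with $V=\operatorname{Re}U[1]$ in place of $U[1]$. So $\Pi=V^2+h^2|dV|_x^2$ satisfies \eqref{eq:freeze}. Write $V=\int e^{i\lambda y\cdot\xi}\,dv(\xi)$, where $dv(-\xi)=\overline{dv(\xi)}$. Then
\[
 \Pi=\frac12\iint|\xi+\xi'|_x^2\,e^{i\lambda y\cdot(\xi-\xi')}\,dv(\xi)\,\overline{dv(\xi')}.
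\]
A nonzero difference $\xi-\xi'$ arises only from $(\xi,\xi')$ and $(-\xi',-\xi)$, and these contribute equally. Take $\mathfrak m=a_\sigma a_{\sigma'}/|\xi+\xi'|_x^2$. Then $\mathfrak m(D)\Pi=V_\sigma\overline{V_{\sigma'}}$, where $V_\sigma$ is obtained by inserting $a_\sigma$ in the integral for $V$. Inserting $a_\sigma$ is a convolution whose kernel is $\lesssim\lambda^2$ and is negligible unless $|y|\lesssim h$. As $U[1]-V$ is small on $Q'(x)$, we may replace $V_\sigma\overline{V_{\sigma'}}(0)$ by $u_\sigma\overline{u_{\sigma'}}(x)$ within the stated error.

In both cases $\mathfrak m$ is supported at frequencies of size $\asymp\lambda\beta$. Up to powers of $L$, it is a smooth cutoff on a $\lambda\beta\times\lambda\beta^2$ rectangle. For large $C$, the mollifier $\varrho_r$ has $|\widehat{\varrho_r}|\le1/2$ on its support, and
\[
 \mathfrak m(D)\Pi=\frac{\mathfrak m}{1-\widehat{\varrho_r}}(D)\,(\Pi-\varrho_r*\Pi).
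\]
The kernel of the last multiplier is $\lesssim|Q'(x)|^{-1}$, and it is negligible outside $\frac12Q'(x)-x$. Since $|\Pi-\varrho_r*\Pi|\ll\osc_r\Pi$, the lemma follows from \eqref{eq:freeze}.
\end{proof}

\section{The angular spread}\label{sec:spread}

Write $\xi_\theta=\xi(x,\omega_\theta)$. For dyadic $\beta$, we measure the crossings at angle $\beta$ by
\[
 B_\beta(x)=\frac1{S(x)}\sum_{\beta\le|\omega_\theta-\omega_{\theta'}|<2\beta}S_\theta(x)S_{\theta'}(x)\,|\xi_\theta+\xi_{\theta'}|_x^2.
\]
Note that $\sum_\beta B_\beta\le4S$. Put
\[
 \beta_0(s)=\lambda^\eps\max(\delta,sN\lambda^{-2}),\qquad B(x)=\sum_{\beta\ge\beta_0(S(x))}B_\beta(x).
\]

\begin{proposition}\label{prop:narrow}
For fixed $0<\eps<1/10$, we have $\int_{\Omega_0}B\to0$ as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: the widest angle.} Suppose not. The function $S$ lies between two fixed powers of $\lambda$. By dyadic pigeonholing, there are a number $b\ge0$ and a sequence of triples $(u,s,\beta)$ with $\lambda\to\infty$ such that
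\begin{equation}\label{eq:admissible}
 \beta=\lambda^{-b+o(1)}\ge\beta_0(s),\qquad \int_{\Omega_0\cap\{s\le S<2s\}}B_\beta\ge\lambda^{-o(1)}.
\end{equation}
A diagonal argument shows that the set of such $b$ is closed. We choose a sequence with $b$ minimal. Necessarily $s\ge\lambda^{-o(1)}$.

Let $\Omega$ be the $\lambda^{-\eps/2}$-neighborhood of $\Omega_0$. If $b>0$, put $\eps'=\min(b,\eps)/10$ and $\alpha=\lambda^{\eps'}\beta$. Then there is $c_1>0$ such that, for large $\lambda$,
\begin{equation}\label{eq:wider}
 \int_{\Omega\cap\{S\le\lambda^{\eps'/2}s\}}\ \sum_{\beta'\ge\alpha/2}B_{\beta'}\le\lambda^{-c_1}.
\end{equation}
Indeed, \eqref{eq:annulus} deals with $\Omega\setminus\Omega_0$. If no $c_1$ worked on $\Omega_0$, pigeonholing along a subsequence would give \eqref{eq:admissible} with exponent at most $b-\eps'$.

\emph{Step 2: an exceptional set.} Let $r=C/(\lambda\beta)$ as in Lemma~\ref{lem:extract}. Then $hrsN+r/\delta\ll\lambda^{-\eps}$. Fix $c_0>0$ small in terms of $\eps$ and, when $b>0$, in terms of $b$ and $c_1$. Let $Z\subset\Omega$ be the set where at least one of
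\begin{equation}\label{eq:good}
 S\le\lambda^{c_0}s,\qquad \Lambda\le\lambda^{c_0}s,\qquad \osc_rE\le\lambda^{-c_0}s,\qquad
 \sum_{\beta'\ge\alpha/2}B_{\beta'}\le\lambda^{-100c_0}s
\end{equation}
fails. The last condition is omitted when $b=0$. By \eqref{eq:L2}, Lemma~\ref{lem:sixth}, Proposition~\ref{prop:smooth} at height $\lambda^{c_0}s$, and \eqref{eq:wider},
\[
 |Z|\ll\lambda^{-c_0/2}s^{-1}.
\]
Only now do we choose $L=\lambda^\kappa$, with $\kappa$ small in terms of $c_0$.

\emph{Step 3: a good rectangle.} If $b>0$, take a boundedly overlapping family of arcs of length $\asymp\alpha$, and assign to each $\sigma$ a member $\tau(\sigma)$ containing its $\alpha$-neighborhood. If $b=0$, let $\tau(\sigma)$ be the whole circle. These are cases (i) and (ii) of Section~\ref{sec:crossing}. Put $M=L^{C_3}$, where the absolute constant $C_3\ge2$ is chosen below.

By \eqref{eq:admissible} and \eqref{eq:L2}, the set of $x\in\Omega_0$ with $s\le S(x)<2s$ and $B_\beta(x)\ge s/L$ has area at least $\lambda^{-o(1)}s^{-1}$. We claim that it contains a point with the following properties.
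\begin{itemize}
\item[(a)] In every rectangle $2Q_\sigma(x)$, the set $Z$ has density at most $\lambda^{-c_0/8}$, and $\{S>Ms\}$ has density at most $M^{-1/4}$.
\item[(b)] We have $\sum_\theta\sum_{|k|>L^5}(1+k^2)^{-1}|u_{\theta,k}(x)|^2\le sL^{-4}$.
\item[(c)] We have
\[
 \sum_\sigma\avg_{LQ_\sigma(x)}\left(\frac{(u_{\sigma^+}^*)^6}{S_{\sigma^+}^2}+\frac{(u_{\tau(\sigma)}^*)^6}{S_{\tau(\sigma)}^2}\cdot\frac{S_\sigma}{S_{\tau(\sigma)}}\right)\le Ls.
\]
\end{itemize}
All these rectangles lie in $\Omega$. Each property fails on area at most $\lambda^{o(1)}(Ls)^{-1}$, which proves the claim. For (a), we use C\'ordoba's theorem \cite{Cor}: the maximal operator over all rotations of a rectangle of eccentricity at most $\lambda$ has $L^2$ norm $\lambda^{o(1)}$. For (b), we use \eqref{eq:L2}. The sum in (c) has integral at most $\lambda^{o(1)}$, by Fubini and Lemma~\ref{lem:sixth}.

Fix such an $x$. Pairs of caps with $|\xi_\theta+\xi_{\theta'}|_x\le1/L$ contribute $O(s/L^2)$ to $B_\beta(x)$. Each $\sigma$ has $O(L^2)$ partners at distance $\asymp\beta$, and $S_\sigma S_{\sigma'}\le(S_\sigma+S_{\sigma'})\min(S_\sigma,S_{\sigma'})$. Hence some pair $\sigma,\sigma'$ crosses at $x$ and has
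\[
 S_\sigma(x),\ S_{\sigma'}(x)\gg sL^{-3}.
\]
Write $Q=Q_\sigma(x)$ and $\tau=\tau(\sigma)$. The pair crosses at every point of $Q$. By \eqref{eq:constant}, we have $S_\sigma\gtrsim s$ and $S_{\sigma^+}+S_{\sigma'^+}\lesssim s$ on $2Q$. Property (b) supplies indices $k,k'$ for Lemma~\ref{lem:overlap}. That lemma and (c) give
\[
 \avg_Q|u_\sigma u_{\sigma'}|^2\gtrsim s^2,\qquad \avg_Q|u_\sigma u_{\sigma'}|^3\lesssim s^3.
\]
By H\"older's inequality, $|u_\sigma u_{\sigma'}|\gtrsim s$ on a subset of $Q$ of density $\gtrsim1$. The powers of $L$ so far do not involve $C_3$. Taking $C_3$ large and using (a), we find $W\subset Q$ such that
\begin{equation}\label{eq:W}
 |W|\gtrsim|Q|,\qquad |u_\sigma u_{\sigma'}|\gtrsim s\ \text{ and }\ S\le Ms\ \text{ on }W.
\end{equation}

\emph{Step 4: comparison of the energies.} We claim that
\begin{equation}\label{eq:compare}
 E=E_\tau+O(\lambda^{-c_0}s)\quad\text{on }2Q\setminus Z.
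\end{equation}
We may assume $b>0$, and then $\alpha\le\lambda^{-10c_0}$. At a point of $2Q\setminus Z$, put $\xi_0=\xi(\omega_\sigma)$. Let $\tau'$ be the arc of caps with $|\xi_\theta+\xi_0|\le\lambda^{-10c_0}$. Since $S_\sigma\gtrsim s$, the last condition in \eqref{eq:good} shows that the two arcs $I$ complementary to $\tau\cup\tau'$ have $S_I\le\lambda^{-78c_0}s$. The bounds on $\Lambda$ and $S$ now give
\[
 u_I^*\le\lambda^{-25c_0}\sqrt s,\qquad u_\tau^*,\ u_{\tau'}^*\le\lambda^{c_0/2}\sqrt s.
\]
Let $\partial_0$ and $\partial_\perp$ be the unit derivatives along and across $\xi_0$. Up to $O(h)$, the amplitudes of $u-ih\partial_0u$ and $-ih\partial_\perp u$ are $1+\langle\xi,\xi_0\rangle$ and $\langle\xi,\xi_0^\perp\rangle$. The first is $2+O(\lambda^{-10c_0})$ on $\tau$ and $O(\lambda^{-10c_0})$ on $\tau'$. The second is $O(\lambda^{-10c_0})$ on both. These error bounds also hold for normalized derivatives. Thus
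\[
 u-ih\partial_0u=2u[\chi_\tau]+O(\lambda^{-9c_0}\sqrt s),\qquad h\partial_\perp u=O(\lambda^{-9c_0}\sqrt s).
\]
Since $u$ is real, adding the squared absolute values proves \eqref{eq:compare}.

\emph{Step 5: the contradiction.} Let $W'$ be the $r$-neighborhood of the union of the rectangles $Q'(x_1)$, $x_1\in W$. We have $W'\subset2Q$ and $2Q'(x_1)\subset R_{|\tau|}(x_1,\omega_\sigma)$. So \eqref{eq:constant} and \eqref{eq:W} give $S_\tau\ll Ms$ on $W'$. By (c),
\begin{equation}\label{eq:UI}
 \frac1{|Q|}\int_{W'}(u_\tau^*)^6\lesssim s^3.
\end{equation}
Integrating Lemma~\ref{lem:extract} over $W$, we obtain
\[
 s\lesssim\frac1{r^2|Q|}\iint_{\substack{x_2,x_3\in W'\\|x_2-x_3|\le r}}|E_\tau(x_2)-E_\tau(x_3)|\,dx_2\,dx_3+\lambda^{-\eps}s.
\]
Pairs with both points outside $Z$ contribute $O(\lambda^{-c_0}s)$, by \eqref{eq:good} and \eqref{eq:compare}. By (a), the other pairs have measure $O(\lambda^{-c_0/8}r^2|Q|)$. Since $E_\tau\ll(u_\tau^*)^2+h$, H\"older's inequality and \eqref{eq:UI} bound their contribution by $\lesssim\lambda^{-c_0/12}s$. We conclude that $1\ll L^C\lambda^{-c_0/12}$ with $C$ independent of $\kappa$. This is false for small $\kappa$.
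\end{proof}

\section{Completion of the concentration estimate}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
It suffices to treat $A=\lambda^{-2\eps}\min(\lambda^{1/2},\lambda^2/N)$ with $0<\eps<1/10$.

Represent a point of $\Gamma\backslash G$ by $g$ with $x=g\cdot i\in\Omega_0$, and let $\omega$ be the boundary point $g\cdot0$. In these coordinates $dg\ll dx\,d\omega$. By \eqref{eq:equiv}, up to a negligible error,
\[
 F_\psi(g)=\delta^{-1/2}u[a](x),\qquad a(g\cdot t)=\psi(t/\delta)(1+t^2)^\nu.
\]
The amplitude $a$ is supported within $O(\delta)$ of $\omega$, and $|a|+\delta|a'|\ll1$. By \eqref{eq:dominate}, $|F_\psi(g)|^2\ll\delta^{-1}\sum_{|\omega_\theta-\omega|\ll\delta}S_\theta(x)$. Hence
\begin{equation}\label{eq:FS}
 \int_{\Gamma\backslash G}\min(|F_\psi|^2,A)\,dg\ll\int_{\Omega_0}\sum_\theta\min(S_\theta,\delta A)\,dx.
\end{equation}

Fix $x\in\Omega_0$ and put $\beta_0=\beta_0(S(x))$. Divide the caps into $O(1)$ arcs $I$, on each of which $|\xi_\theta+\xi_{\theta'}|_x\ge1$. By the definition of $B$,
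\[
 \sum_{\substack{\theta,\theta'\in I\\|\omega_\theta-\omega_{\theta'}|\ge2\beta_0}}S_\theta S_{\theta'}\le SB.
\]
So for some $\theta\in I$, the caps of $I$ at distance at least $2\beta_0$ from $\theta$ have total mass at most $\min(S_I,SB/S_I)\le(SB)^{1/2}$. There are $O(\beta_0/\delta)$ other caps in $I$. It follows that
\[
 \sum_\theta\min(S_\theta,\delta A)\ll A\beta_0+(SB)^{1/2}\le\lambda^{-\eps}(1+S)+(SB)^{1/2}.
\]
By \eqref{eq:L2}, Cauchy--Schwarz and Proposition~\ref{prop:narrow}, the right side of \eqref{eq:FS} tends to zero.
\end{proof}

\end{document}
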